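\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\uu}{\mathbf u}
\newcommand{\sv}{\mathbf s}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\newtheorem{problem}{Problem}

\begin{document}

\title{Anderson localization for lacunary potentials:\\ all couplings, all energies, and two exceptional ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider discrete Schr\"odinger operators on the half-line with potential $f(a_nx+\phi_n)$, where $f$ is a non-constant real trigonometric polynomial, the phases $\phi_n$ are arbitrary, and $a_{n+1}/a_n\to\eta>1$. Such potentials are expected to behave like random ones, with a positive Lyapunov exponent at every energy and Anderson localization for almost every $x$. We prove this, together with dynamical localization, for every real $\eta$ other than the golden ratio $(1+\sqrt5)/2$ and the silver ratio $1+\sqrt2$. Nothing is assumed about the size of $f$, the rate of convergence, or the existence of an underlying dynamical system. Both exceptions are genuine: for $2\cos(a_nx)$ along the Fibonacci or the Pell numbers, the Lyapunov exponent vanishes at an explicit energy. For $f=\lambda\cos$ we determine all ratios, couplings and energies at which this can happen, and we obtain pure point spectrum for every $\eta>1$ and every $\lambda\neq0$.

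\bigskip
\noindent\textbf{Subjectclass:} Primary 47B36, 37H15; Secondary 42A55, 82B44
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Let $f$ be a non-constant real trigonometric polynomial of period $2\pi$, let $(\phi_n)_{n\ge1}$ be any real sequence, and let $(a_n)_{n\ge1}$ be positive real numbers with
\[
\lim_{n\to\infty}\frac{a_{n+1}}{a_n}=\eta\in(1,\infty).
\]
For $x\in\R$ we consider the operator on $\ell^2(\mathbb N)$ given by
\[
(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+f(a_nx+\phi_n)\psi_n,\qquad n\ge1,\quad \psi_0=0.
\]
Its transfer matrices at the energy $E\in\R$ are
\[
M_n(x,E)=A(a_nx+\phi_n)\cdots A(a_1x+\phi_1),\qquad
A(\theta)=\begin{pmatrix}E-f(\theta)&-1\\1&0\end{pmatrix}.
\]
For bounded non-degenerate i.i.d.\ potentials, the transfer matrices grow exponentially at every energy \cite{F}. Moreover, the operator is almost surely \emph{Anderson localized}: it has pure point spectrum with exponentially decaying eigenfunctions \cite{CKM}. Lacunary systems imitate independent variables in many limit theorems \cite{SZ}, and one may ask whether they do so here as well.

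The basic case is the doubling map, $a_n=2^n$. Chulaevsky and Spencer \cite{CS} proved positivity of the Lyapunov exponent, and Bourgain and Schlag \cite{BS} proved localization, at small coupling and away from the energies $0,\pm2$; see also \cite{BB}. For $f=\lambda\cos$, Herman's method \cite{He} gives the lower bound $\log(|\lambda|/2)$, which is void for $|\lambda|\le2$. Damanik and Killip \cite{DK} obtained positivity at almost every energy. They stated the expectation that, at every coupling, positivity holds at \emph{every} energy and the operator is localized.

Avila, Damanik and Zhang \cite{ADZ1} asked, for hyperbolic base dynamics in general, when the set of energies with zero exponent is empty. They showed that it is discrete for non-constant H\"older sampling functions and empty for generic ones. They also proved localization throughout the spectrum at small coupling \cite{ADZ2}. Monotone sampling functions are treated in \cite{Z,PWP}. Without stationarity, results are available for independent and for Markov potentials \cite{GK,Go}. We are not aware of a localization result for frequencies such as $\pi^n$, $(3/2)^n$ or $2^n+1$.

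In this paper we decide for which ratios $\eta$ the expected behavior holds for all trigonometric polynomials.

\subsection{Positivity and localization for a general ratio limit}

We write $\eta_{\rm g}=(1+\sqrt5)/2$ and $\eta_{\rm s}=1+\sqrt2$, and we denote the standard basis of $\ell^2(\mathbb N)$ by $(\delta_n)$.

\begin{thmalpha}[General ratio limit]\label{thA}
Suppose that $\eta\notin\{\eta_{\rm g},\eta_{\rm s}\}$.
\begin{itemize}
\item[(i)] There is $\gamma>0$, depending only on $f$ and $\eta$, such that for every $E\in\R$,
\[
\liminf_{n\to\infty}\frac1n\log\|M_n(x,E)\|\ge\gamma\qquad\text{for almost every }x.
\]
\item[(ii)] For almost every $x$ the operator $H_x$ is Anderson localized, and there are $C_x,c>0$ with
\[
\sup_{t\in\R}\big|\langle\delta_n,e^{-itH_x}\delta_1\rangle\big|\le C_xe^{-cn},\qquad n\ge1.
\]
\end{itemize}
\end{thmalpha}

Since $f$ may be replaced by $\lambda f$, the theorem covers every non-zero coupling.

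\begin{example}
Theorem~\ref{thA} applies to $a_n=\eta^n$ and $a_n=\lfloor\eta^n\rfloor$ whenever $\eta>1$ is transcendental, rational, or a Salem number. It also applies to $a_n=2^n$ and $a_n=2^n+1$. If $f$ is evaluated at one coordinate of an orbit of the cat map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, then freezing one coordinate of the initial point gives a potential of our form with $\eta=\eta_{\rm g}^2$.
\end{example}

\subsection{Two examples with vanishing Lyapunov exponent}

Let $F_n$ and $P_n$ be the Fibonacci and the Pell numbers. Both sequences start with $0,1$ at $n=0,1$, and they satisfy $F_{n+1}=F_n+F_{n-1}$ and $P_{n+1}=2P_n+P_{n-1}$. Their ratio limits are $\eta_{\rm g}$ and $\eta_{\rm s}$.

\begin{thmalpha}[Vanishing Lyapunov exponent]\label{thB}
For the potential $2\cos(F_nx)$ at $E=-1$, and for the potential $2\cos(P_nx)$ at $E=0$, we have $\|M_n(x,E)\|=\mathcal O(n^9)$ for almost every $x$.
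\end{thmalpha}

Thus neither of the two ratios can be admitted in Theorem~\ref{thA}. Both examples lie exactly at the coupling where Herman's bound becomes zero.

\subsection{The golden and the silver ratio}

For the cosine, Theorem~\ref{thB} accounts for all exceptions. Given $f=\lambda\cos$, put
\[
\mathcal E=\begin{cases}\{-1,1\}&\text{if }|\lambda|=2\text{ and }\eta=\eta_{\rm g},\\
\{0\}&\text{if }|\lambda|=2\text{ and }\eta=\eta_{\rm s},\\
\varnothing&\text{otherwise.}\end{cases}
\]

\begin{thmalpha}[The exceptional ratios]\label{thC}
Let $f=\lambda\cos$ with $\lambda\ne0$, and let $\eta\in\{\eta_{\rm g},\eta_{\rm s}\}$. If $|\lambda|\neq2$, then the conclusions of Theorem~\ref{thA} hold. If $|\lambda|=2$ and $J$ is a compact interval disjoint from $\mathcal E$, then (i) holds for $E\in J$ with some $\gamma=\gamma(J)>0$, and (ii) holds on the spectral subspace of $J$. In all cases $H_x$ has pure point spectrum for almost every $x$.
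\end{thmalpha}

Shifting all phases by $\pi$ changes the sign of the potential, which amounts to changing the sign of $E$. Hence every energy in $\mathcal E$ is exceptional for suitable frequencies and phases.

The proof runs as follows. If the transfer matrices fail to grow, a limiting procedure (Section~\ref{sec:growth}) gives a stationary system with an invariant line, or pair of lines, which varies analytically in one expanding direction and in some contracting directions. Here we use holonomies and the invariance principle in the tradition of \cite{L,BGV,AV,ADZ1}, and a reduction of cocycles with zero exponent as in \cite{Th}; see Section~\ref{sec:prep}. The main step is Section~\ref{sec:rigid}. There we show that the slopes of these lines are quotients of band-limited functions, and that convexity of the resulting support functions determines $\eta$. Localization then follows by an elimination of double resonances modelled on \cite{BS}.

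\subsection{Open problems}

\begin{problem}
Is $H_x$ almost surely localized if one only assumes the Hadamard condition $a_{n+1}/a_n\ge q>1$? Our proof needs the ratio limit to produce contracting directions.
\end{problem}

\begin{problem}
For $\eta\in\{\eta_{\rm g},\eta_{\rm s}\}$, find all trigonometric polynomials that admit an exceptional energy. What are the transport exponents in the examples of Theorem~\ref{thB}?
\end{problem}

\section{Preparations for the proof of Theorems \ref{thA} and \ref{thC}}\label{sec:prep}

After rescaling $a_n$ and $\phi_n$, we may assume that $2\pi$ is the least period of $f$. Let $r$ be the degree of $f$. Locally uniformly in $E$,
\begin{equation}\label{eq:A}
\log\|A(\theta)^{\pm1}\|\le C+r|\operatorname{Im}\theta|,\qquad\theta\in\C.
\end{equation}
In this section and the next, $E$ is fixed.

\subsection{The limit systems}

Let $\T=\R/2\pi\Z$, and let $T$ be the shift $(T\omega)_n=\omega_{n+1}$ on two-sided sequences. Real sequences act on $\T^\Z$ by translation. Put $\uu=(\eta^n)_{n\in\Z}$, and let $X$ be the closure of $\R\uu$ in $\T^\Z$. If $\eta$ is transcendental, then $X=\T^\Z$. If $\eta$ is algebraic with primitive minimal polynomial $P\in\Z[z]$, then $X=\{\omega:P(T)\omega=0\}$, by duality and Gauss's lemma. We distinguish two kinds of ratios.

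\medskip\noindent\emph{First kind: $\eta$ is transcendental, or $|P(0)|\ge2$.} Then there is
\begin{equation}\label{eq:theta}
\vartheta\in X\quad\text{with}\quad\vartheta_0\ne0\quad\text{and}\quad\vartheta_n=0\ \text{ for all }n\ge1.
\end{equation}
In the algebraic case, take $\vartheta_0=2\pi/P(0)$ and solve the recurrence backwards. We put $Y^s=\{0\}$.

\medskip\noindent\emph{Second kind: $|P(0)|=1$.} Then $\eta$ has a conjugate in the open unit disc. If some such conjugate $\zeta$ is non-real, put $Y^s=\{(\operatorname{Re}c\zeta^n)_n:c\in\C\}$. Otherwise let $Y^s$ be spanned by the sequences $(\zeta^n)_n$ for two such conjugates, or for the single one if there is only one.

\medskip
In both cases $Y=\R\uu\oplus Y^s$ is a $T$-invariant space of dimension $d\le3$ which maps into $X$. We fix a norm $|\cdot|$ on it.

An \emph{$\eta$-measure} is an ergodic $T$-invariant probability measure $\PP$ on $\T^\Z$ which is invariant under $\R\uu$, and hence under $X$. Fix such a measure. Let $\Lambda\ge0$ be the Lyapunov exponent of $A_n(\omega)=A(\omega_n)\cdots A(\omega_1)$.

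\subsection{Invariant forms}

Let $\mathcal Q$ be the projective space of real symmetric $2\times2$ matrices, with the action $A\cdot Q=AQA^{\mathsf T}$. Each $Q\in\mathcal Q$ is proportional to $vw^{\mathsf T}+wv^{\mathsf T}$ for a unique unordered pair of lines $\C v,\C w$, which may be equal or complex conjugate. Their \emph{slopes} $v_1/v_2$ and $w_1/w_2$ are the roots of
\begin{equation}\label{eq:slopes}
Q_{22}m^2-2Q_{12}m+Q_{11}=0.
\end{equation}
An \emph{invariant form} is a measurable map $Q:\T^\Z\to\mathcal Q$ which, almost everywhere, depends only on $(\omega_n)_{n\ge1}$ and satisfies $Q(T\omega)=A(\omega_1)\cdot Q(\omega)$.

For an entire function $G\not\equiv0$ put $\type G=\liminf_{\rho\to\infty}\rho^{-1}\log\max_{|z|=\rho}\|G(z)\|$. We call $Q$ \emph{entire along} $y\in Y$ if there is a constant $C_0$ with the following property. For almost every $\omega$ there is an entire function $G$ with values in the symmetric matrices, with constant determinant and $\type G\le C_0$, such that $G(t)$ represents $Q(\omega+ty)$ for $t=0$ and for almost every $t\in\R$.

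\begin{lemma}\label{lem:pos}
If $\Lambda>0$, then the Oseledets stable line defines an invariant form which is entire along every $y\in Y^s$.
\end{lemma}

\begin{proof}
The stable line is invariant and depends only on $(\omega_n)_{n\ge1}$. Let $\psi$ be a decaying solution for the potential $f(\omega_n)$. Let $K(\cdot,j)$ be the solution with $K(j,j)=0$ and $K(j-1,j)=1$. By Oseledets' theorem, $\|(\psi_{j+1},\psi_j)\|=e^{-\Lambda j+o(j)}$, and $|K(n,j)|\le e^{\Lambda(j-n)+o(j)}$ for $0\le n\le j$. Every $y\in Y^s\otimes\C$ decays exponentially as $j\to+\infty$. Hence the Volterra equation
\[
\psi_n(y)=\psi_n+\sum_{j>n}K(n,j)\big(f(\omega_j)-f(\omega_j+y_j)\big)\psi_j(y)
\]
can be solved by iteration, locally uniformly in $y$. The result is a solution for the potential $f(\omega_n+y_n)$, which is entire in $y$ and differs from $\psi_n$ by $\mathcal O(e^{-(\Lambda+c)n})$. In particular it is non-zero and decays.

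Let $H_\omega(y)$ be the linear map on the stable line which sends $(\psi_1,\psi_0)$ to $(\psi_1(y),\psi_0(y))$. Then
\begin{equation}\label{eq:equiv}
A_k(\omega+y)H_\omega(y)=H_{T^k\omega}(T^ky)A_k(\omega).
\end{equation}
Choose $M$ such that $\{\omega:\sup_{|y'|\le1}\|H_\omega(y')\|\le M\}$ has positive measure. Let $y\in Y^s\setminus\{0\}$, and let $k$ run through the times at which $T^k\omega$ visits this set. Put $\rho_k=1/|T^ky|$, so that $k=\mathcal O(\log\rho_k)$. By \eqref{eq:A} and \eqref{eq:equiv},
\begin{equation}\label{eq:type}
\log\max_{|z|=\rho_k}\|H_\omega(zy)\|\le\log M+Ck+r\rho_k\sum_{j\ge1}|y_j|.
\end{equation}
Thus $G=vv^{\mathsf T}$ with $v(z)=(\psi_1(zy),\psi_0(zy))^{\mathsf T}$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:zero}
If $\Lambda=0$, then there is an invariant form which is entire along each vector of some basis of $Y$.
\end{lemma}

\begin{proof}
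An \emph{invariant family} is a measurable family of probability measures $\pi_\omega$ on the real projective line with $A(\omega_1)_*\pi_\omega=\pi_{T\omega}$. Such families exist. We use three known facts.
\begin{itemize}
\item If $\Lambda=0$, every invariant family depends only on $(\omega_n)_{n\ge1}$ \cite{L,AV}.
\item A probability measure on the projective line with no atom of mass $\ge1/2$ has an $\mathrm{SL}_2(\R)$-equivariant barycentre in the hyperbolic plane, that is, among the definite forms \cite{DE}.
\item Let an integrable function on an ergodic system have mean zero. Then almost every point of a given set returns to that set infinitely often with Birkhoff sum in $[-1,1]$ \cite{At}.
\end{itemize}

\noindent\emph{Step 1: choice of $Q$.} One of the following holds.
\begin{itemize}
\item[(a)] There is a measurable equivariant field of definite forms.
\item[(b)] There is a measurable equivariant field of pairs of distinct real lines.
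\item[(c)] There is only one invariant family, and it consists of point masses.
\end{itemize}
Indeed, if (a) fails, then every invariant family has one or two atoms of mass $\ge1/2$. If (b) also fails, there is exactly one invariant line. No invariant family has mass off this line, since that part, once normalized, would give a further invariant line or pair.

Let $Q$ be the field in (a) or (b), or the line in (c). It is determined by an invariant family, namely by the rotation invariant measures of the definite forms or by the uniform measures on the lines. So $Q$ is an invariant form.

\medskip\noindent\emph{Step 2: holonomies.} The space $Y$ is a direct sum of $T$-invariant subspaces $Y'$ on which $T$ or $T^{-1}$ is a conformal contraction. We treat the first case; the second follows by reversing time. We have
\[
A_n(\omega)^{-1}A_n(\omega+y)=\prod_{j=n}^{1}\Big(I+A_j(\omega)^{-1}\big(A(\omega_j+y_j)-A(\omega_j)\big)A_{j-1}(\omega)\Big).
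\]
Since $\|A_j(\omega)\|=e^{o(j)}$, the limit $H_\omega(y)=\lim_nA_n(\omega+y)^{-1}A_n(\omega)$ exists and is entire in $y\in Y'\otimes\C$. It has determinant one and satisfies \eqref{eq:equiv}, hence \eqref{eq:type}. For real $y,y'$ it also satisfies $H_\omega(y+y')=H_{\omega+y}(y')H_\omega(y)$. It therefore suffices to prove that
\begin{equation}\label{eq:hol}
Q(\omega+y)=H_\omega(y)\cdot Q(\omega)\qquad\text{for almost all }(\omega,y)\in\T^\Z\times Y'.
\end{equation}
For then, by Fubini's theorem, $G(z)=H_\omega(zy)\cdot Q(\omega)$ works for almost every direction $y\in Y'$.

\medskip\noindent\emph{Step 3: proof of \eqref{eq:hol}.} Consider first case (c). The set of all measurable families is compact and convex in the weak topology. The abelian group $Y'$ acts on it through $H$ by continuous affine maps, and $T$ normalizes this action. Applying the Markov--Kakutani theorem twice, we find a family fixed by both $Y'$ and $T$. It must be the unique invariant family, which gives \eqref{eq:hol}.

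In cases (a) and (b), almost every point $\omega$ of a given set returns to that set along a sequence of times $n$ with $\|A_n(\omega)\|$ bounded. In case (a) this is Poincar\'e recurrence to subsets on which $Q$ lies in a compact set of definite forms. In case (b) we pass to subsets on which the angle between the two lines is bounded below. We then apply \cite{At} to the logarithmic expansion along a line, on the ergodic components of the two-point extension. This function has mean zero because $\Lambda=0$, and $\det A_n=1$ controls the other line.

Put $\beta(\omega,y)=\operatorname{dist}\big(H_\omega(y)^{-1}\cdot Q(\omega+y),Q(\omega)\big)$. By Lebesgue's differentiation theorem on the $Y'$-orbits, the mean of $\beta(\omega,\cdot)$ over balls shrinking to $0$ tends to zero for almost every $\omega$. By Egorov's theorem, the convergence is uniform on sets of measure close to one. Along the above return times to such a set, \eqref{eq:equiv} gives $\beta(\omega,y)\le C_\omega\beta(T^n\omega,T^ny)$. Hence $\beta(\omega,\cdot)$ has mean zero on every ball centred at $0$.
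\end{proof}

\section{Rigidity of invariant forms}\label{sec:rigid}

This section is devoted to the following result.

\begin{prop}\label{prop:rigid}
Suppose that some $\eta$-measure admits an invariant form $Q$ which is entire along each vector of a basis of $Y$. Then $\eta\in\{\eta_{\rm g},\eta_{\rm s}\}$. If in addition $f=\lambda\cos$, then $|\lambda|=2$ and $E\in\mathcal E$.
\end{prop}

\subsection{Band-limited representatives}

We use the given basis to identify $Y$ with $\R^d$, but $y_n$ always denotes the $n$-th term of the sequence $y$. Let $\mathcal P$ be the ring of functions in $L^2(Y)$ with compactly supported Fourier transform. Let $\mathcal P_B$ consist of those with spectrum in $[-B,B]^d$. All these functions are entire.

\begin{lemma}\label{lem:band}
There is $B$ such that, for almost every $\omega$, there is a symmetric matrix $R\not\equiv0$ with entries in $\mathcal P_B$ such that $R(y)\in\C\,Q(\omega+y)$ for almost every $y\in Y$. Moreover $-\det R=F^2$ for some $F\in\mathcal P_B$.
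\end{lemma}

\begin{proof}
Choose $h>0$ with $C_0h<0.2$ and put $B=0.9\pi/h$.

\medskip\noindent\emph{Step 1: a solution on a lattice.} Identify the complex symmetric matrices with $\C^3$. In $\ell^2(h\Z^d;\C^3)$ let $\Pi_\omega$ be the orthogonal projection onto the sequences whose value at each point $y$ lies in $\C\,Q(\omega+y)$. Let $\Pi'$ be the orthogonal projection onto the restrictions of elements of $\mathcal P_B^3$.

The set $\Omega_0$ of those $\omega$ for which the two ranges intersect trivially is invariant under $h\Z^d$. Suppose that $\PP(\Omega_0)>0$. The bounded covariant families of operators over $\Omega_0$ form a finite von Neumann algebra. Its trace $\tau$ is the mean over $\Omega_0$ of the trace of the diagonal block at the origin. Kaplansky's formula \cite[Chapter V]{Ta} gives
\[
\tau(\Pi\wedge\Pi')\ge\tau(\Pi)+\tau(\Pi')-\tau(I)=1+3\cdot0.9^d-3>0,
\]
which is a contradiction. So for almost every $\omega$ and almost every $y^*\in Y$ there is $R\in\mathcal P_B^3\setminus\{0\}$ with $R(y)\in\C\,Q(\omega+y)$ on $y^*+h\Z^d$.

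\medskip\noindent\emph{Step 2: from the lattice to $Y$.} Call $y$ good if the functions $G$ exist at $\omega+y$ for all $d$ basis directions. By Fubini's theorem we can choose $y^*$ such that, for each $k=0,\dots,d$, almost every point of $y^*+\R^k\times h\Z^{d-k}$ is good.

Consider a coordinate line on which the desired inclusion holds along a two-sided progression of good points with difference $h$. The functions $G$ based at different good points of this line are everywhere linearly dependent. Fix one of them. Then the $2\times2$ minors of the pair of vectors $(R,G)$ vanish on the progression. If one minor did not vanish identically, Jensen's formula and the bound $\|R(z)\|\le Ce^{B|\operatorname{Im}z|}$ would give
\[
\frac2h\le\frac{2B}{\pi}+C_0=\frac{1.8}h+C_0,
\]
contrary to the choice of $h$. So the inclusion holds at all good points of the line. Induction on $k$ proves the first assertion.

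\medskip\noindent\emph{Step 3: the square root.} We may assume that $\det R\not\equiv0$. On almost every coordinate line, $R=cG$ with $c$ meromorphic and $\det G$ constant. So $-\det R$ has an entire square root on such a line.

We use the following form of Hartogs' theorem. Let $F$ be holomorphic on $D\times U$, where $D$ is a disc and $U$ is a domain. Suppose that $F(\cdot,w)$ extends to $\C$ for a set of real points $w\in U$ of positive Lebesgue measure. Then $F$ extends to $\C\times U$. (Such a set is not pluripolar, so Hartogs' lemma applies to $k^{-1}\log|c_k(w)|$, where $c_k$ are the Taylor coefficients; see \cite{Kl}.)

Start with a local branch $F$ of $\sqrt{-\det R}$ near a real point, and extend it in one variable at a time. We obtain an entire $F$ with $|F|\le C\|R\|$. The Paley--Wiener theorem gives $F\in\mathcal P_B$.
\end{proof}

Almost surely $R_{22}\not\equiv0$. Otherwise, by Poincar\'e recurrence, there would be three times $n$ at which $Q(T^n(\omega+y))$ has the slope $\infty$ for almost all $y$. For a set of $y$ of positive measure, some non-zero solution would then vanish at two given sites. This is impossible, since the relevant entry of the transfer matrix is a trigonometric polynomial in $y$ whose restriction to $\R\uu$ has a non-zero leading coefficient. Shifting time by one, we also get $R_{11}\not\equiv0$.

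Fix a typical $\omega$ and apply Lemma~\ref{lem:band} at each point $T^k\omega$. By \eqref{eq:slopes}, both slopes of $Q(T^k(\omega+y))$ have the form
\begin{equation}\label{eq:quot}
F(T^ky)/F'(T^ky),\qquad F,F'\in\mathcal P_B\setminus\{0\}.
\end{equation}
Let $m_0$ be one of the slopes at time $0$, regarded as an element of the field of fractions of $\mathcal P$. Define $m_n$ for all $n\in\Z$ by
\begin{equation}\label{eq:ric}
m_n+\frac1{m_{n-1}}=E-f(\omega_n+y_n).
\end{equation}
By invariance, $m_k$ is a slope at time $k$, and so it has the form \eqref{eq:quot}.

\subsection{Support functions}

For $F\in\mathcal P\setminus\{0\}$ put $\sigma_F(y)=r^{-1}\max\{\langle\xi,y\rangle:\xi\in\operatorname{supp}\widehat F\}$. This function is convex and positively homogeneous, and $\sigma_{F+F'}\le\max(\sigma_F,\sigma_{F'})$. By the theorem of supports \cite[Theorem 4.3.3]{Ho}, $\sigma_{FF'}=\sigma_F+\sigma_{F'}$. So $\sigma$ extends to the field of fractions, and the last two properties persist. On the right-hand side of \eqref{eq:ric} it takes the value $|y_n|$. Putting $\mu_n=\sigma_{m_n}$, we conclude that
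\begin{equation}\label{eq:trop}
\max\{\mu_n(y),\,-\mu_{n-1}(y),\,|y_n|\}\quad\text{is attained at least twice.}
\end{equation}

For each $k$, the denominator and numerator in \eqref{eq:quot} are the terms $\psi_k$ and $\psi_{k+1}$ of a solution $(\psi_n)_{n\in\Z}$ in $\mathcal P$ with $\psi_{n+1}/\psi_n=m_n$. Write $\nu_n^k=\sigma_{\psi_n}$. Then
\begin{equation}\label{eq:conv}
\begin{gathered}
\nu^k_n\text{ is convex},\qquad\nu^k_{n+1}-\nu^k_n=\mu_n,\\
|\nu^k_k(y)-\nu^k_k(y')|+|\mu_k(y)-\mu_k(y')|\le C|T^k(y-y')|.
\end{gathered}
\end{equation}

Call $y$ \emph{generic} if no term $y_n$ vanishes. For generic $y$, induction in \eqref{eq:trop} gives
\begin{equation}\label{eq:prop}
\begin{aligned}
\mu_n(y)\ge0&\quad\Longrightarrow\quad\mu_j(y)=|y_j|&&\text{for all }j>n,\\
\mu_n(y)<|y_n|&\quad\Longrightarrow\quad\mu_j(y)=-|y_{j+1}|&&\text{for all }j<n.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:axes}
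For all $n$ we have $\mu_n(y)=|y_n|$ on $\R\uu$ and $\mu_n(y)=-|y_{n+1}|$ on $Y^s$.
\end{lemma}

\begin{proof}
Convexity gives $\nu^k_n(y)+\nu^k_n(-y)\ge0$. Let $y\in\R\uu\setminus\{0\}$. Letting $k\to-\infty$ in \eqref{eq:conv}, we obtain
\[
\sum_{j<n}\big(\mu_j(y)+\mu_j(-y)\big)\ge0\qquad\text{for all }n.
\]
If the assertion fails at $y$, then \eqref{eq:prop} shows that $\mu_j(y)=-|y_{j+1}|$ and $\mu_j(-y)\le|y_j|$ for all sufficiently negative $j$. The sum is then at most $-|y_n|$ for sufficiently negative $n$, a contradiction.

For generic $y\in Y^s$, letting $k\to+\infty$ gives $\sum_{j\ge n}(\mu_j(y)+\mu_j(-y))\le0$. If the assertion fails, then $\mu_j(y)=|y_j|$ and $\mu_j(-y)\ge-|y_{j+1}|$ for large $j$, and the sum is at least $|y_n|$ for large $n$. The remaining $y\in Y^s$ are covered by continuity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

\noindent\emph{Step 1: $\eta$ is not of the first kind.} Otherwise take $\vartheta$ as in \eqref{eq:theta}. We may assume that $\omega+\vartheta$ is also typical. Since $Q$ depends only on the coordinates $n\ge1$, we can use the same $m_0$ for both points. Let $m'_{-1}$ be the preceding slope for $\omega+\vartheta$. By \eqref{eq:ric},
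\[
f(\omega_0+\vartheta_0+y_0)-f(\omega_0+y_0)=\frac1{m_{-1}}-\frac1{m'_{-1}}.
\]
The left-hand side is a non-zero real trigonometric polynomial, because $2\pi$ is the least period of $f$. So it satisfies $\sigma(\uu)\ge0$. By Lemma~\ref{lem:axes}, the right-hand side satisfies $\sigma(\uu)\le-1/\eta$. This is a contradiction.

\medskip\noindent\emph{Step 2: $\dim Y^s=1$.} Write $y=y^u+y^s$ with $y^u\in\R\uu$ and $y^s\in Y^s$. Define
\begin{align*}
\nu^-_n(y)&=\sum_{j<n}\big(\mu_j(y)-\mu_j(y^s)\big)+\sum_{j>n}|y^s_j|,\\
\nu^+_n(y)&=-\sum_{j\ge n}\big(\mu_j(y)-\mu_j(y^u)\big)+\sum_{j<n}|y^u_j|.
\end{align*}
By \eqref{eq:conv} these series converge to continuous positively homogeneous functions. By Lemma~\ref{lem:axes}, $\nu^\pm_{n+1}-\nu^\pm_n=\mu_n$. The first sum in $\nu^-_n$ is the limit of $\nu^k_n(y)-\nu^k_n(y^s)$ as $k\to-\infty$. Hence $\nu_n^-$ is convex in $y^u$ for fixed $y^s$. Likewise, $\nu_n^+$ is convex in $y^s$ for fixed $y^u$.

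Suppose that $\dim Y^s=2$. Then there is $y^s\in Y^s$ with $y^s_0=0$ and $y^s_1\ne0$. Since $\mu_1(y^s)\le0$, we have $\mu_1(y)<|y_1|$ near $y^s$. By \eqref{eq:prop} and continuity, $\mu_j(y)=-|y_{j+1}|$ there for all $j\le0$. Thus, for small $t$,
\[
\nu^-_1(t\uu+y^s)=\text{const}-\sum_{j\le1}\big(|t\eta^j+y^s_j|-|y^s_j|\big).
\]
This function of $t$ is concave, and the term $j=0$ gives it a corner at $t=0$. So it is not convex, a contradiction.

Therefore $\eta$ has exactly one conjugate $\zeta$ in the open unit disc, and $\zeta$ is real. From now on we write $y=t\uu+t'\sv$, where $\sv=(\zeta^n)_n$.

\medskip\noindent\emph{Step 3: $\nu_n^+=\nu_n^-$.} The difference $\Delta=\nu^-_n-\nu^+_n$ does not depend on $n$. It vanishes on both axes by Lemma~\ref{lem:axes}. Moreover,
\[
\Delta=\lim_{n\to+\infty}\Big(\nu^-_n-\sum_{j<n}|y^u_j|\Big),\qquad
-\Delta=\lim_{n\to-\infty}\Big(\nu^+_n-\sum_{j>n}|y^s_j|\Big).
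\]
So on each open quadrant, $\Delta$ is convex in $t$ and concave in $t'$. A positively homogeneous function which is convex in one of the two variables is jointly convex wherever the other variable has a fixed sign. Hence $\Delta$ is linear on each quadrant, and so $\Delta=0$.

Write $\nu_n=\nu_n^\pm$. By the same remark, $\nu_n$ is convex on the four open coordinate half-planes, and hence on $Y$. In particular,
\begin{equation}\label{eq:grad}
|\partial_t\nu_n|\le\nu_n(\pm\uu)=\frac{\eta^n}{\eta-1},\qquad
|\partial_{t'}\nu_n|\le\nu_n(\pm\sv)=\frac{|\zeta|^{n+1}}{1-|\zeta|}.
\end{equation}

\medskip\noindent\emph{Step 4: determination of $\eta$.} Put $\epsilon=\sgn\zeta$ and consider the linear forms
\[
p_n=\frac{t\eta^n}{\eta-1}+\frac{t'\zeta^n}{\zeta-1},\qquad
q_n=\frac{t\eta^{n+1}}{1-\epsilon\eta}+\frac{t'\zeta^{n+1}}{1-\epsilon\zeta}.
\]
Suppose that $t>0$ and that $\mu_j(y)=|y_j|$ for all $j\ge n$. Then the formula for $\nu_n^+$ reads
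\[
\nu_n(y)=p_n+2\sum_{j\ge n:\ y_j<0}y_j.
\]
The right-hand side is one of countably many linear forms. At almost every such $y$, the gradient of $\nu_n$ agrees with that of this form. By \eqref{eq:grad} the sum must then be empty. The case $t<0$ is symmetric.

Similarly, suppose that $t'>0$ and that $\mu_j(y)=-|y_{j+1}|$ for all $j<n$. Then the formula for $\nu_n^-$ reads
\[
\nu_n(y)=\epsilon^{n+1}q_n+2\sum_{j\le n:\ \epsilon^jy_j<0}\epsilon^jy_j,
\]
and again the sum is almost always empty.

By Lemma~\ref{lem:axes} and \eqref{eq:prop}, the first situation occurs near $\pm\uu$ and the second near $\pm\sv$. Convexity therefore gives $\nu_n\ge\max(|p_n|,|q_n|)$ everywhere. We have also shown, for almost every $y$, that
\begin{equation}\label{eq:signs}
\begin{aligned}
\mu_j=|y_j|\ \text{ for all }j\ge n&\quad\Longrightarrow\quad\nu_n=|p_n|,\quad\sgn y_n=\sgn t,\\
\mu_j=-|y_{j+1}|\ \text{ for all }j<n&\quad\Longrightarrow\quad\nu_n=|q_n|,\quad\sgn y_n=\sgn(t'\zeta^n).
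\end{aligned}
\end{equation}
The inequality $\nu_0(\uu)\ge|q_0(\uu)|$ says that $\eta(\eta-1)\le|1-\epsilon\eta|$. Hence
\begin{equation}\label{eq:small}
\zeta<0\qquad\text{and}\qquad\eta\le1+\sqrt2.
\end{equation}

Now let $y$ be generic with $tt'\ne0$. By \eqref{eq:conv} and Lemma~\ref{lem:axes}, $\mu_j(y)$ is positive for large $j$ and negative for very negative $j$. Let $n$ be the first index with $\mu_n(y)\ge0$. By \eqref{eq:prop} and \eqref{eq:signs}, almost always $\nu_{n+1}=|p_{n+1}|$ and $\nu_{n-1}=|q_{n-1}|$. These two values differ for almost every $y$, because $p_{n+1}\ne\pm q_{n-1}$ as linear forms. Thus $\mu_n\neq-\mu_{n-1}$, and \eqref{eq:trop} gives $\mu_n=|y_n|$ or $\mu_{n-1}=-|y_n|$.

It follows that, for almost every $y$, one of the two hypotheses in \eqref{eq:signs} holds at each index. In particular
\begin{equation}\label{eq:nu}
\nu_n=\max(|p_n|,|q_n|).
\end{equation}
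Take $t>0>t'$. By \eqref{eq:signs}, $\nu_0=|p_0|$ where $y_0=t+t'>0$, and $\nu_0=|q_0|$ where $y_0<0$. Continuity at $(t,t')=(1,-1)$ yields
\[
\frac{\eta-\zeta}{(\eta-1)(1-\zeta)}=\frac{\eta-\zeta}{(1+\eta)(1+\zeta)},\qquad\text{that is,}\qquad\eta\zeta=-1.
\]
So the roots of $P$ are permuted by $z\mapsto-1/z$, and $\eta$ is the only root outside the closed unit disc. A root on the unit circle would make $P$ reciprocal, so that $1/\eta$ would be a second root inside the disc. Hence $P=\pm(z^2-kz-1)$ with a positive integer $k$. By \eqref{eq:small} we have $k\in\{1,2\}$, that is, $\eta\in\{\eta_{\rm g},\eta_{\rm s}\}$.

\medskip\noindent\emph{Step 5: the cosine.} Let $f=2b\cos$, so that $r=1$. The linear forms $y\mapsto y_n$ generate a lattice $\Gamma$ of rank two. The function $Q(\omega+y)$ is periodic under the dual lattice $\Gamma^*=\{y:y_n\in2\pi\Z\text{ for all }n\}$. Translations by $\Gamma^*$ permute the two slopes, so every $m_k$ is $2\Gamma^*$-periodic.

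Apply the Bloch--Floquet decomposition for this lattice to the numerator and denominator in \eqref{eq:quot}. On a suitable fibre we obtain $m_k$ as a quotient of two trigonometric polynomials with frequencies in $\frac12\Gamma$. Their Newton polygons have width $\mathcal O(\eta^k)$ in the coefficient of $t$, and width $\mathcal O(|\zeta|^k)$ in the coefficient of $t'$.

Such trigonometric polynomials form a unique factorization domain. Write $m_0=\psi_1/\psi_0$ in lowest terms, and extend $\psi$ by
\begin{equation}\label{eq:cos}
\psi_{n+1}+\psi_{n-1}+b\big(e^{i(\omega_n+y_n)}+e^{-i(\omega_n+y_n)}\big)\psi_n=E\psi_n.
\end{equation}
Consecutive terms stay coprime. So $\psi_k$ divides the denominator found above, and its Newton polygon obeys the same width bounds. The function $\sigma_{\psi_k}-\nu_k$ does not depend on $k$. Its two partial derivatives have oscillation $\mathcal O(\eta^k)$ and $\mathcal O(|\zeta|^k)$ for every $k\in\Z$, so it is linear.

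After multiplying $\psi$ by an exponential, we may therefore assume by \eqref{eq:nu} that the Newton polygon of $\psi_n$ has vertices $\pm p_n,\pm q_n$. Here
\[
p_n=y_{n+1},\quad q_n=y_{n-1}\quad\text{if }\eta=\eta_{\rm g},\qquad\qquad
p_n=q_n=\tfrac12(y_n+y_{n-1})\quad\text{if }\eta=\eta_{\rm s}.
\]
All these vertices lie in the coset $p_0+\Gamma$. We discard the frequencies outside this coset, which preserves \eqref{eq:cos}. The remaining frequencies of $\psi_n$ are among $0,\pm y_{n+1},\pm y_{n-1}$ in the golden case, and they are $\pm p_n$ in the silver case.

Let $\alpha_n>0$ be the product of the moduli of the coefficients of $\psi_n$ at $\pm p_n$. Define $\beta_n>0$ in the same way at $\pm q_n$. Comparing coefficients in \eqref{eq:cos} at $\pm p_{n+1}=\pm(y_n+p_n)$ and at $\pm q_{n-1}=\pm(y_n-q_n)$ gives
\begin{equation}\label{eq:ab}
\alpha_{n+1}=b^2\alpha_n,\qquad\beta_{n-1}=b^2\beta_n.
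\end{equation}
In the silver case $\alpha_n=\beta_n$, and the coefficient at $p_n$ gives $E=0$. In the golden case the coefficients at $\pm y_{n+1}$ and $\pm y_{n-1}$ give $b^2\beta_n=E^2\alpha_n$ and $b^2\alpha_n=E^2\beta_n$. So $E^2=b^2$, and again $\alpha_n=\beta_n$. In both cases \eqref{eq:ab} now gives $|b|=1$, and hence $E\in\mathcal E$. \qed

\section{Growth of the transfer matrices}\label{sec:growth}

From now on we work under the hypotheses of Theorem~\ref{thA}, with $\mathcal E=\varnothing$, or of Theorem~\ref{thC}. Let $J$ be a compact interval disjoint from $\mathcal E$.

\subsection{Growth in the mean}

Let $\mathcal K_D$ be the set of holomorphic maps $v:\{|z|<3\}\to\C^2$ which are real on the real axis and satisfy $\max_{|z|\le2}\|v\|=1$ and $\sup\|v\|\le e^D$. This set is compact for locally uniform convergence.

\begin{prop}\label{prop:mean}
There is $\gamma_0>0$ such that, for every $D$ and all $L\ge L_0(D)$,
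\[
\frac1\delta\int_0^\delta\log\frac{\|A_L(\omega+t\uu)v(t)\|}{\|v(t)\|}\,dt\ge\gamma_0L
\]
for all $E\in J$, $\omega\in\T^\Z$, $\delta\in[\frac12,1]$ and $v\in\mathcal K_D$.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of data $(D,L,E,\omega,\delta,v)$ with $L\to\infty$ along which the left-hand side is at most $o(L)$. Moreover, $L$ can be taken as large as we like in terms of $D$. By Cartan's lemma, $\int_0^1\log\|v\|$ is bounded below on $\mathcal K_D$, so we may assume that $\int_0^\delta\log\|v\|\ge-L$. We may also assume that the energies converge and, by approximation on $|z|\le2$, that each $v$ is a polynomial.

Put $v_n(z)=A_n(\omega+z\uu)v(z)$. Choose $n\in\{0,\dots,L-1\}$ and $t\in[0,\delta]$ uniformly at random, and consider the random pair
\[
\omega'=T^n(\omega+t\uu),\qquad w(z)=v_n(t+\eta^{-n}z).
\]
We regard $w$ up to positive factors, normalized by $\max_{|z|\le1}\|w\|=1$.

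\medskip\noindent\emph{Step 1: tightness.} Let $e_n(t)=\log\max_{|z-t|\le\eta^{-n}}\|v_n(z)\|$. By \eqref{eq:A} we have $\log\|v(t)\|-Cn\le e_n(t)\le Cn$, and for $n\ge k$,
\[
0\le\log\max_{|z|\le\eta^k}\|w(z)\|\le e_{n-k}(t)-e_n(t)+C\eta^k.
\]
The differences telescope when we average over $n$. So the expectation of the middle term over the event $n\ge k$ is at most $C\eta^k$. By Montel's theorem, the laws of $(\omega',w)$ have a weak limit point. By Fatou's lemma, $\type w<\infty$ almost surely under this limit.

\medskip\noindent\emph{Step 2: invariance.} Replacing $n$ by $n+1$, or $t$ by $t+s\eta^{-n}$, changes the law of $(n,t)$ by $o(1)$ in total variation. So the limit law is invariant under the continuous maps
\[
\mathcal T(\omega,w)=\big(T\omega,\ z\mapsto A(\omega_1+z)w(z/\eta)\big),\qquad
\mathcal S_s(\omega,w)=\big(\omega+s\uu,\ w(\cdot+s)\big),
\]
where $A$ is taken at the limit energy $E\in J$. Invariance under $\mathcal S_s$ shows that $w(0)\ne0$ almost surely. Hence the bounded function $g=\log(\|A(\omega_1)w(0)\|/\|w(0)\|)$ is almost everywhere continuous, and our assumption gives $\mathbb Eg\le0$.

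We have $\mathcal T\mathcal S_s=\mathcal S_{\eta s}\mathcal T$. Therefore every $\mathcal T$-invariant $\varphi\in L^2$ satisfies
\[
\|\varphi\circ\mathcal S_s-\varphi\|_2=\|\varphi\circ\mathcal S_{\eta^{-n}s}-\varphi\|_2\to0.
\]
So almost all ergodic components of $\mathcal T$ are invariant under the flow. We pass to one with $\mathbb Eg\le0$ and $\type w<\infty$. Its marginal on $\T^\Z$ is an $\eta$-measure. The map $\mathcal T$ sends $w$ to a function of type at most $r+\eta^{-1}\type w$. Stationarity thus gives $\type w\le r\eta/(\eta-1)$.

\medskip\noindent\emph{Step 3: contradiction.} If $\Lambda=0$, then Lemma~\ref{lem:zero} provides a form as in Proposition~\ref{prop:rigid}. Suppose that $\Lambda>0$. Then $n^{-1}\log\|A_n(\omega)w(0)\|\to\mathbb Eg\le0$, so $w(0)$ spans the stable line. By flow invariance, $w(t)$ spans the stable line at $\omega+t\uu$ for almost every $t$. Taking $G=ww^{\mathsf T}$, we see that the stable line is entire along $\uu$. By Lemma~\ref{lem:pos} it is also entire along $Y^s$. In both cases Proposition~\ref{prop:rigid} contradicts our hypotheses.
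\end{proof}

\subsection{Large deviations}

We return to the potential $f(a_nx+\phi_n)$ and write $U_n=(\psi_{n+1},\psi_n)^{\mathsf T}$ for a real solution. Let $\mathcal D_n$ be the partition of $\R$ into dyadic intervals whose length lies in $(1/(2a_n),1/a_n]$. For large $n$ these partitions are nested. We write $\PP_I$ for normalized Lebesgue measure on an interval $I$. Fix $C_1$ with $\|A(\theta)\|\le e^{C_1}$ for real $\theta$ and $E\in J$.

\begin{lemma}\label{lem:ldt}
Let $\gamma=\gamma_0/5$. For every $K\ge1$ there are $c,C,n_0>0$ with the following property. Let $k\ge n_0$, $I\in\mathcal D_k$ and $E\in J$, and let the solution start from a unit vector $U_k$ which does not depend on $x$. Then, for $\ell\ge1$ and $k\le n\le k+K\ell$,
\[
\PP_I\big(\|U_{n+\ell}\|<e^{\gamma\ell}\|U_n\|\big)\le Ce^{-c\ell}.
\]
\end{lemma}

\begin{proof}
Each $U_j$ is an entire function of $x$. Let $x_j$ be the left endpoint of the interval of $\mathcal D_j$ containing $x$. Call $j$ \emph{regular} for $x$ if a multiple of $z\mapsto U_j(x_j+z/a_j)$ belongs to $\mathcal K_D$. This event is $\mathcal D_j$-measurable.

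\medskip\noindent\emph{Step 1: for every $x$, most indices are regular.} Put $\Phi_j(\rho)=\log\max_{|z-x|\le\rho}\|U_j(z)\|$ and $e_j=\Phi_j(4/a_j)$. Choose $h\in\mathbb N$ with $a_{j+h}\ge4a_j$ for all large $j$. By \eqref{eq:A} we have $|e_j|\le C(j-k)$ and
\[
0\le\Phi_j(4/a_j)-\Phi_j(1/a_j)\le e_j-e_{j+h}+C.
\]
The middle term exceeds $D$ if $j$ is not regular. Summing over $j$, we see that at most $CK\ell/D$ of the indices in $[n,n+\ell)$ are not regular. We fix $D$ so large that this number is at most $\varepsilon\ell$, where $\varepsilon(\gamma_0/2+C_1)=\gamma_0/8$. Then we fix $L\ge L_0(D)$.

\medskip\noindent\emph{Step 2: drift at regular indices.} Let $Z_j$ be the infimum of $\log(\|U_{j+L}\|/\|U_j\|)$ over the interval of $\mathcal D_{j+L'}$ containing $x$. Then $|Z_j|\le C_1L$. We claim that, if $L'$ and $n_0$ are large enough,
\[
\mathbb E[Z_j\mid\mathcal D_j]\ge\gamma_0L/2\qquad\text{whenever $j$ is regular.}
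\]
Otherwise take counterexamples with $L',j\to\infty$, and substitute $x=x_j+t/a_j$. Along a subsequence the energies, the $L$ phases, the rescaled interval lengths and the elements of $\mathcal K_D$ all converge. Also $a_{j+i}/a_j\to\eta^i$. Away from the finitely many zeros of the limit $v$, the integrands converge boundedly to the integrand in Proposition~\ref{prop:mean}. This contradicts that proposition.

\medskip\noindent\emph{Step 3: conclusion.} On each residue class modulo $L'$, the variables $Z_j-\mathbb E[Z_j\mid\mathcal D_j]$ are bounded martingale differences. By Azuma's inequality, outside a set of probability $Ce^{-c\ell}$,
\[
\sum_{n\le j<n+\ell}Z_j\ge L\ell\Big((1-\varepsilon)\frac{\gamma_0}2-\varepsilon C_1-\frac{\gamma_0}8\Big)=\frac{\gamma_0L\ell}4.
\]
The left-hand side is at most $L\log(\|U_{n+\ell}\|/\|U_n\|)+2C_1L^2$, and the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{thA} and \ref{thC}}

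Lemma~\ref{lem:ldt} with $n=k$ and the Borel--Cantelli lemma give assertion (i) for $E\in J$. For $|E|\ge3+\|f\|_\infty$ the Dirichlet solution grows at least like $2^n$. This proves all our claims about (i).

For (ii), we let all constants refer to a compact interval $J'$ which is disjoint from $\mathcal E$ and contains $J$ in its interior. Define
\[
\Theta(x,E;n,\ell)=\min_{\|U_n\|=1}\ \max_{|j-n|\le\ell}\|U_j\|,
\]
where the minimum runs over real solutions at energy $E$. There is $C_2$ such that $\Theta$ changes by at most $1$ when $E\in J'$ and the potential on $[n-\ell,n+\ell]$ change by at most $e^{-C_2\ell}$.

\begin{lemma}\label{lem:theta}
There are $\kappa,C>0$ such that, if $n-\ell$ is large enough, $I\in\mathcal D_{n-\ell}$ and $E\in J'$, then
\[
\PP_I\big(\Theta(x,E;n,\ell)<e^{\kappa\ell}\big)\le Ce^{-\kappa\ell}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Put $\ell'=\lfloor\gamma\ell/(2C_1)\rfloor$ and apply Lemma~\ref{lem:ldt} twice with $k=n-\ell$. Outside an exponentially small set, there is a solution with
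\[
\|U_n\|=1,\qquad\|U_{n-\ell}\|\le e^{-\gamma\ell},\qquad\|U_{n+\ell'}\|\ge e^{\gamma\ell'}.
\]
Let $W$ be any solution with $\|W_n\|=1$. If $|\det(U_n,W_n)|\ge e^{-\gamma\ell/2}$, then constancy of the Wronskian gives $\|W_{n-\ell}\|\ge e^{\gamma\ell/2}$. Otherwise we decompose $W_n$ along $U_n$ and $U_n^\perp$, and obtain $\|W_{n+\ell'}\|\ge\frac12e^{\gamma\ell'}-1$.
\end{proof}

\begin{lemma}\label{lem:final}
There is $c>0$ such that the following holds for almost every $x$ and all $n\ge n(x)$. For every $E\in J$, every real solution with $\psi_0=0$ satisfies
\[
|\psi_1\psi_n|\le e^{-cn}\max_{j\le2n}\psi_j^2.
\]
\end{lemma}

\begin{proof}
We restrict $x$ to an interval between two consecutive integers.

\medskip\noindent\emph{Step 1.} Consider the sites $k_i=C_3i\ell$ for $1\le i\le N$. If the integer $C_3$ is large, then the potential on $[k_i-\ell,k_i+\ell]$ varies by at most $e^{-C_2\ell}$ on each interval of $\mathcal D_{k_{i+1}-\ell}$. So, for fixed $E$, there is a $\mathcal D_{k_{i+1}-\ell}$-measurable set which contains $\{\Theta(x,E;k_i,\ell)<e^{\kappa\ell}-1\}$ and is contained in $\{\Theta(x,E;k_i,\ell)<e^{\kappa\ell}\}$. By Lemma~\ref{lem:theta} and successive conditioning, the intersection of these $N$ sets has measure at most $(Ce^{-\kappa\ell})^N$.

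Take $N>2C_2/\kappa$, and sum over an $e^{-C_2\ell}$-net of energies in $J$. The Borel--Cantelli lemma gives the following for almost every $x$ and all large $\ell$: for every $E\in J$ there is $k\le C_3N\ell$ with $\Theta(x,E;k,\ell)\ge e^{\kappa\ell}-2$.

\medskip\noindent\emph{Step 2.} Given $n$, put $\ell=\lfloor n/(4C_3N)\rfloor$ and $\ell'=\lfloor\varepsilon n\rfloor$, where $0<\varepsilon<1/4$. For $I\in\mathcal D_{n-\ell'}$ fix a point $x_I\in I$. Let $S_I$ be the set of eigenvalues in $J'$ of the restrictions of $H_{x_I}$ to the intervals $[1,k]$ with $k\le n/4$. This set has at most $n^2$ elements. By Lemma~\ref{lem:theta} and the Borel--Cantelli lemma, for almost every $x$ and all large $n$,
\begin{equation}\label{eq:good}
\Theta(x,E';n,\ell')\ge e^{\kappa\ell'}\qquad\text{for all }E'\in S_I,\text{ where }x\in I.
\end{equation}

\medskip\noindent\emph{Step 3.} Normalize $\max_{j\le2n}|\psi_j|=1$. If $|\psi_1|\le e^{-\kappa\ell/2}$, there is nothing to prove. Otherwise, Step 1 gives $k\le n/4$ with $|\psi_{k+1}|\le Ce^{-\kappa\ell}$. Thus $E$ lies within $Ce^{-\kappa\ell/2}$ of an eigenvalue of the restriction of $H_x$ to $[1,k]$. Hence
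\[
\operatorname{dist}(E,S_I)\le Ce^{-\kappa\ell/2}+C\,\frac{a_{\lfloor n/4\rfloor}}{a_{n-\ell'}}\le e^{-C_2\ell'},
\]
provided that $\varepsilon$ was chosen small enough. Now \eqref{eq:good} gives $\Theta(x,E;n,\ell')\ge e^{\kappa\ell'}-1$, and so $|\psi_n|\le Ce^{-\kappa\ell'}$.
\end{proof}

Fix $x$ as in Lemma~\ref{lem:final}, and let $\varrho$ be the spectral measure of the cyclic vector $\delta_1$. The solutions $\psi_n(E)$ with $\psi_0=0$ and $\psi_1=1$ are the orthonormal polynomials of $\varrho$. Therefore, for large $n$,
\[
\sup_t\big|\langle\delta_n,e^{-itH_x}\mathbf 1_J(H_x)\delta_1\rangle\big|\le\int_J|\psi_n|\,d\varrho\le e^{-cn}\sum_{j\le2n}\int\psi_j^2\,d\varrho=2ne^{-cn}.
\]
This is the dynamical bound. It also shows that $\sum_ne^{cn/2}|\psi_n(E)|<\infty$ for $\varrho$-almost every $E\in J$. So $\varrho$ is carried on $J$ by eigenvalues. Every eigenvalue is an atom of $\varrho$, and hence all eigenfunctions with energy in $J$ decay exponentially.

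If $\mathcal E=\varnothing$, we choose $J$ to contain the spectrum. Otherwise we exhaust $\R\setminus\mathcal E$ by countably many compact intervals, and note that the finite set $\mathcal E$ carries no continuous spectrum. This proves Theorems~\ref{thA} and~\ref{thC}. \qed

\section{Proof of Theorem \ref{thB}}

Put $\theta_n=F_nx$. The Fibonacci recurrence gives
\[
2\cos\theta_n\cos\theta_{n+1}=\cos\theta_{n+2}+\cos\theta_{n-1},\qquad
2\cos\theta_n\cos\theta_{n-1}=\cos\theta_{n+1}+\cos\theta_{n-2}.
\]
Hence $u_n=\cos\theta_{n+1}-\cos\theta_{n-1}$ satisfies
\[
(2\cos\theta_n+1)u_n=\cos\theta_{n+2}-\cos\theta_{n-2}=u_{n+1}+u_{n-1}.
\]
So $\psi_n=(-1)^nu_n$ is a bounded solution at $E=-1$.

For the Pell numbers, put $\chi_n=(P_n+P_{n-1})x/2$. Then $P_nx\pm\chi_n=\chi_{n\pm1}$, and therefore
\[
2\cos(P_nx)\cos\chi_n=\cos\chi_{n+1}+\cos\chi_{n-1}.
\]
So $\psi_n=(-1)^n\cos\chi_n$ is a bounded solution at $E=0$.

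In the first case $|\psi_n|=2|\sin((F_{n+1}+F_{n-1})x/2)\sin(F_nx/2)|$. In both cases, the Borel--Cantelli lemma thus gives $\|U_n\|\ge|\psi_n|\ge n^{-4}$ for almost every $x$ and all large $n$.

Write any other solution as $W_n=\alpha_nU_n+\beta_nU_n^\perp$, where $U_n^\perp$ is $U_n$ rotated by a right angle. Constancy of the Wronskian gives $|\beta_n|\le C\|U_n\|^{-2}=\mathcal O(n^8)$. The one-step matrices and their inverses are bounded, so $|\alpha_{n+1}-\alpha_n|\le C|\beta_n|$. Hence $\|W_n\|=\mathcal O(n^9)$. \qed

\end{document}
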